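\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The third and fourth moment of spinor $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the third moment of central values of spinor $L$-functions for Siegel cusp forms of a single large weight $k$, and the fourth moment for weights in an interval $[K,K+K^{1/3+\varepsilon}]$, both with a power saving. For the second moment we reduce the error term from $k^{-1/2+\varepsilon}$ to $k^{-3/2+\varepsilon}$.
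\end{abstract}

\maketitle

\section{Introduction}

The difficulty of a moment of $L$-functions is roughly measured by the ratio between the logarithm of the conductor and the logarithm of the size of the family. At ratio $4$, a sharp bound for the moment recovers the convexity bound for each term. In higher rank, asymptotic formulae usually stop well short of this threshold, because the off-diagonal terms of the summation formulae are hard to exploit. In this paper we come close to it for holomorphic Siegel cusp forms of degree two.

Let $\mathcal B_k$ be an orthogonal Hecke basis of the cusp forms of even weight $k\geq 6$ for ${\rm Sp}_4(\Z)$. For large $k$ it has $\asymp k^3$ elements. We keep the normalizations of \cite{Bl}. Thus
$$F(Z)=\sum_T a_F(T)(\det T)^{\frac k2-\frac34}e(\tr TZ)$$
with real $a_F(T)$, the spinor $L$-function $L(s,F)$ has centre $1/2$ and conductor $\asymp k^2$, and the harmonic weights are
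$$\omega_{F,k}=c_k\frac{a_F(I)^2}{\|F\|^2},\qquad c_k=\frac{\pi^{1/2}}4(4\pi)^{3-2k}\Gamma(k-3/2)\Gamma(k-2).$$
If $F$ is not a Saito--Kurokawa lift, then B\"ocherer's conjecture, proved by Furusawa and Morimoto \cite{FM}, gives
\begin{equation}\label{boech}
\omega_{F,k}\asymp \frac{L(1/2,F)L(1/2,F\times\chi_{-4})}{k^3L(1,\pi_F,{\rm Ad})}.
\end{equation}
A weighted $r$-th moment is therefore an average of products of $r+2$ central values.

Following work of Kowalski, Saha and Tsimerman \cite{KST} outside the critical strip, Blomer \cite[Theorem 2]{Bl} evaluated the weighted second moment, with quadratic twists, up to an error $O(k^{-1/2+\varepsilon})$. He posed the fourth moment, averaged over $K\leq k\leq 2K$, as a challenge. Since then Waibel \cite{Wa} has treated the second moment in the level aspect, Zhao \cite{Zh} has used an average over $k$ to study low-lying zeros, and Blomer and Das \cite{BD} have computed the first moment of the standard $L$-function. To our knowledge no moment beyond the second has been evaluated.\\

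We first describe the main terms. Let $r\in\{2,3,4\}$ and fix fundamental discriminants $q_1,\dots,q_r$, which may be $1$ and need not be coprime or distinct. Let $\chi_j=\chi_{q_j}$. Products of characters are taken pointwise, so they may be imprimitive. Put $\mathcal L(s,\chi)=L(s,\chi)L(s,\chi\chi_{-4})$ and
$$\gamma_j(z)=\Big(\frac{|q_j|}{2\pi}\Big)^{2z}\frac{\Gamma(1+z)\Gamma(k-1+z)}{\Gamma(k-1)},$$
$$\mathcal Z(\mathbf z)=\frac{\prod_{j}\mathcal L(1+z_j,\chi_j)\prod_{i<j}L(1+z_i+z_j,\chi_i\chi_j)}{L(3+z_1+\dots+z_4,\chi_1\cdots\chi_4\chi_{-4})},$$
where the denominator is omitted if $r\leq3$. The function
\begin{equation}\label{main}
\mathcal M_k(\mathbf w)=\sum_{\epsilon\in\{\pm1\}^r}\mathcal Z(\epsilon_1w_1,\dots,\epsilon_rw_r)\prod_j\gamma_j(\epsilon_jw_j)
\end{equation}
has the shape predicted by \cite{CFKRS}. Near $0$ its terms have at most simple poles along $w_j=0$ and, if $q_i=q_j$, along $w_i=\pm w_j$. The sum is invariant under the reflections in these hyperplanes, so it is holomorphic at $0$. Let
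$$\mathcal E_r(k)=\sum_{F\in\mathcal B_k}\omega_{F,k}\prod_{j=1}^rL(1/2,F\times\chi_j)-\mathcal M_k(0).$$

\begin{theorem}\label{thm1}
For even $k\geq6$ and $\varepsilon>0$ we have
$$\mathcal E_2(k)\ll k^{-3/2+\varepsilon},\qquad \mathcal E_3(k)\ll k^{-1/2+\varepsilon}.$$
If $\Phi$ is a smooth function with support in $[0,1]$, $K\geq 6$ and $1\leq H\leq K$, then
\begin{equation}\label{fourth}
\frac1H\sum_{k\ {\rm even}}\Phi\Big(\frac{k-K}H\Big)\mathcal E_4(k)\ll K^{1/2+\varepsilon}H^{-3/2}.
\end{equation}
The implied constants depend on $\varepsilon$, $\Phi$ and the $q_j$.
\end{theorem}

The bound for $\mathcal E_2$ saves the square root of the size of the family. The bound \eqref{fourth} answers Blomer's question with an error $O(K^{-1+\varepsilon})$, and it gives an asymptotic formula as soon as $H\geq K^{1/3+\varepsilon}$. This is also the interval length in Jutila's fourth moment bound \cite{Ju} for ${\rm GL}(2)$. The ratio mentioned at the outset is $8/3$ in \cite{Bl,BD}. It is $10/3$ for our third moment and $18/5$ for our fourth. Ratio $4$ would be the fourth moment for a single weight, and there we obtain only the upper bound $O(k^{1/2+\varepsilon})$.

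\begin{cor}\label{cor1}
There are monic polynomials $P_6$ and $P_{10}$ of degrees $6$ and $10$ such that
$$\sum_{F\in\mathcal B_k}\omega_{F,k}L(1/2,F)^3=\frac{\pi^3}{360}P_6(\log k)+O(k^{-1/2+\varepsilon}),$$
and such that for $q_1=\dots=q_4=1$ the bound \eqref{fourth} holds with $\frac{2\pi}{4725}P_{10}(\log k)$ in place of $\mathcal M_k(0)$.
\end{cor}

The fourfold non-vanishing result of \cite{Bl} extends to five and six central values.

\begin{cor}\label{cor2}
Let $q_1,\dots,q_4$ be fundamental discriminants. For every sufficiently large even $k$ there is a non-lift $F\in\mathcal B_k$ with
$$L(1/2,F)L(1/2,F\times\chi_{-4})\prod_{j\leq3}L(1/2,F\times\chi_{q_j})\neq0.$$
For every sufficiently large $K$ there are an even $k\in[K,K+K^{1/3+\varepsilon}]$ and a non-lift $F\in\mathcal B_k$ for which this holds with the product over $j\leq4$.
\end{cor}

We sketch the proof for $H=1$. After Kitaoka's formula we apply Poisson summation in two variables. The matrix Bessel function turns into a Legendre function, and the off-diagonal term becomes roughly
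$$k^{-3/2}X^{-2}\sum_{n,y}\sum_{b,c}\alpha_{n,y}\beta_{b,c}\sum_{hh'=nb+yc}w(h/h'),$$
with all variables of size $X=k^{r-2}$. Here $b,c$ are invariants of the matrix modulus of the Kloosterman sum, and all oscillation is contained in $\alpha_{n,y}$. The equation says that the fractions $b/c$ and $-y/n$ are congruent modulo $h$. Young's large sieve for rational numbers \cite{Yo} therefore saves a factor $X$, provided that $w$ has mean zero. We arrange this with an approximate functional equation whose test function vanishes on all hyperplanes $z_i=\pm z_j$. This is a several-variable form of a device familiar from \cite{HY}, and it also removes every off-diagonal main term.\\

\textbf{Notation and conventions.} Let $\ell=k-3/2$ and $q_0=|q_1\cdots q_r|$. The value of $\varepsilon$ may change from line to line. We write $A\lle B$ for $A\ll K^\varepsilon B$, and \emph{negligible} means $O_A(K^{-A})$ for all $A$. Let $\theta_x=x\,\partial/\partial x$. A smooth function is \emph{flat} if applying any $j\geq0$ such operators gives $O_j(K^{(1+j)\varepsilon})$. Mellin transforms are marked by a tilde. The $p$-part of $n$ is $n_p$, and the \emph{content} of an integral vector or matrix is the gcd of its entries. By Rankin's trick, for $m\leq K^{O(1)}$ there are $\lle1$ integers $n\leq K^{O(1)}$ with $n\mid m^\infty$. Hence, for a bounded number of variables,
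\begin{equation}\label{rad}
\sum_{n_1,n_2,\ldots\leq K^{O(1)}}\frac1{\rad(n_1n_2\cdots)}\lle1 .
\end{equation}

\section{Products of spinor $L$-functions}

The function $\gamma_j(z)L(1/2+z,F\times\chi_j)$ is even and decays rapidly in vertical strips. It is holomorphic except for possible simple poles at $z=\pm1$. Moreover,
\begin{equation}\label{andr}
a_F(I)L(s,F\times\chi)=\mathcal L(s+1/2,\chi)\sum_m\frac{\chi(m)a_F(mI)}{m^s}.
\end{equation}
For these facts see \cite{An,KR} and \cite[Section 2]{Bl}. We need the analogue of \eqref{andr} for two factors.

The letter $\Lambda$ always denotes a finite index sublattice of $\Z[i]=\Z^2$ with $\Z[i]\Lambda=\Z[i]$. We write $M$ for its index, fix $G$ with $\Lambda=G\Z^2$ and $\det G=M$, and put $T_\Lambda=G^\top G$. This is a primitive quadratic form. We use $\Lambda',M',G'$ in the same way. Every finite index sublattice is a Gaussian multiple of some $\Lambda$, so
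\begin{equation}\label{count}
\sum_\Lambda M^{-s}=\frac{\zeta(s-1)}{L(s,\chi_{-4})}.
\end{equation}
The next lemma is a version of the unramified computations of Sugano \cite{Su} and Furusawa \cite{Fu}. We give a direct proof.

\begin{lemma}\label{product}
For large $\Re s_1,\Re s_2$, the product $a_F(I)L(s_1,F\times\chi_1)L(s_2,F\times\chi_2)$ equals
$$L(s_1+s_2,\chi_1\chi_2)\prod_{j=1}^2\mathcal L(s_j+\tfrac12,\chi_j)\sum_{\Lambda}\sum_{m_1,m_2}\frac{a_F(m_1m_2T_\Lambda)}{M^{1/2}}\prod_{j=1}^2\frac{\chi_j(m_jM)}{(m_jM)^{s_j}}.$$
\end{lemma}

\textbf{Proof.} Let $B(L,M)=M^{-1/2}\sum a_F(LT_\Lambda)$, summed over $\Lambda$ of index $M$. Fix a prime $p$ and $L,M$ coprime to $p$. Write $B_{l,m}=B(p^lL,p^mM)$, $B_{-1,m}=0$ and $\chi=\chi_{-4}(p)$. The reciprocal Euler factor is $\mathcal Q(x)=1-\lambda x+\ast x^2-\lambda x^3+x^4$, and the Hecke relation \cite{An} reads
$$\lambda a_F(T)=a_F(pT)+a_F(T/p)+p^{-1/2}\sum_{[\Z^2:g\Z^2]=p}a_F(g^\top Tg/p).$$

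If $m=0$, then $1+\chi$ of the index $p$ sublattices of $\Lambda$ fail to generate $\Z[i]$. They are the lattices $\Lambda\cap(\varpi)$ with $|\varpi|^2=p$, and $\Lambda\mapsto\varpi^{-1}(\Lambda\cap(\varpi))$ permutes the $\Lambda$ of index $M$. If $m\geq1$, the only such sublattice is $p\Lambda^-$, where $\Lambda^-\subseteq\Z[i]$ is the unique lattice containing $\Lambda$ with index $p$. With $\sigma=(1+\chi)p^{-1/2}$ we obtain
$$\lambda B_{l,m}=B_{l+1,m}+B_{l-1,m}+B_{l-1,m+1}+\begin{cases}\sigma B_{l,0},&m=0,\\(1-\chi/p)B_{l+1,0},&m=1,\\B_{l+1,m-1},&m\geq2.\end{cases}$$
These relations express each $B_{l,m}$ linearly in the $B_{l',0}$. So by \eqref{andr}, $B$ is $a_F(I)$ times a multiplicative function, and $\sum_lB_{l,0}x^l=B_{0,0}\mathcal P(x)/\mathcal Q(x)$ with $\mathcal P(x)=1-\sigma x+\chi x^2/p$.

Put $y=x_1x_2$ and $\mathcal F(x)=\sum B_{l,m}x^ly^m$. Summing the relations shows that
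$$\Big(\lambda-x-\frac1x-\frac xy-\frac yx\Big)x\mathcal F(x)+\Big(\frac{x^2}y-\sigma x+\frac{\chi y}p\Big)B_{0,0}\frac{\mathcal P(x)}{\mathcal Q(x)}$$
is independent of $x$. We compare $x=x_1$ with $x=x_2$. At both points the first bracket equals $\Theta=\lambda-x_1-x_1^{-1}-x_2-x_2^{-1}$. Since $x_2^2\mathcal Q(x_1)-x_1^2\mathcal Q(x_2)=\Theta y(1-y)(x_1-x_2)$, we get
$$\sum_{l_1,l_2,m}B_{l_1+l_2,m}x_1^{l_1}x_2^{l_2}y^m=\frac{x_1\mathcal F(x_1)-x_2\mathcal F(x_2)}{x_1-x_2}=B_{0,0}(1-y)\frac{\mathcal P(x_1)\mathcal P(x_2)}{\mathcal Q(x_1)\mathcal Q(x_2)}.$$
The lemma follows on taking $x_j=\chi_j(p)p^{-s_j}$. \qed

\section{The Petersson formula and the main term}\label{sec3}

For an integral $2\times2$ matrix $C$ with $\det C\neq0$, let $X(C)$ be the set of pairs $(S,S')$ of rational symmetric matrices, modulo integral ones, for which the symplectic matrix
$$\begin{pmatrix}S'C&S'CS-C^{-\top}\\C&CS\end{pmatrix}$$
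is integral. Let $\Kl(Q,T;C)=\sum_{X(C)}e(\tr ST+\tr S'Q)$. For a matrix $P$ with eigenvalues $s_1^2,s_2^2>0$ let
$$\mathcal J_\ell(P)=\int_0^{\pi/2}J_\ell(4\pi s_1\sin\phi)J_\ell(4\pi s_2\sin\phi)\sin\phi\,d\phi .$$
For binary forms $P,S$ with coefficients $(p_1,p_2,s)$ and $(s_1,s_2,s)$ let
$$H^\pm(P,S;c)=\sideset{}{^*}\sum_{d_1\,(c)}\sum_{d_2\,(c)}e\Big(\frac{\bar d_1(sd_2^2\mp p_2d_2+p_1)+s_2d_2+d_1s_1}c\mp\frac{p_2s_2}{2cs}\Big).$$
The inner sum is a Gauss sum, so $H^\pm\ll c^{3/2}(c,s)^{1/2}$. Kitaoka's formula \cite{Ki}, in the form of \cite[Section 3]{Bl}, is as follows.

\begin{lemma}\label{kit}
We have $c_k\sum_{F\in\mathcal B_k}a_F(T)a_F(Q)\|F\|^{-2}=(\Delta^0+\Delta_k^1+\Delta_k^2)(T,Q)$, where
\begin{align*}
\Delta^0&=\tfrac18\#\{U\in{\rm GL}_2(\Z):U^\top TU=Q\},\\
\Delta^1_k&=\frac{(-1)^{k/2}\sqrt2\pi}8\sum_{\pm}\sum_{s,c\geq1}\sum_{U,V}\frac{H^\pm(UQU^\top,V^{-1}TV^{-\top};c)}{c^{3/2}s^{1/2}}J_\ell\Big(\frac{4\pi\sqrt{\det TQ}}{cs}\Big),\\
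\Delta_k^2&=\pi^2\sum_{\det C\neq0}\frac{\Kl(Q,T;C)}{|\det C|^{3/2}}\mathcal J_\ell(TC^{-1}QC^{-\top}).
\end{align*}
Here $U$ and $V^{-1}$ are unimodular matrices determined by their bottom rows. These rows run over the primitive representations of $s$ by $Q$ (up to sign) and by $T$, respectively.
\end{lemma}

We have $|J_\ell(x)|\leq\min(1,(2x/\ell)^\ell)$. So these sums converge absolutely and grow polynomially in $T,Q$, uniformly in $k$. For the same reason we may always discard terms with a Bessel argument below $\ell/4$. All summation variables below will then be $O(K^{O(1)})$.

We pair the first $L$-function with the third, and the second with the fourth. If $r\leq3$ we fix $m_4=M'=1$, and if $r=2$ we also fix $m_3=M=1$. Write
$$M_1=M_3=M,\qquad M_2=M_4=M',\qquad\bM=MM',\qquad M_0=\min(M,M').$$
By \eqref{andr} and Lemma \ref{product}, for large $\Re z_j$ the sum $\sum_F\omega_{F,k}\prod_jL(1/2+z_j,F\times\chi_j)$ equals
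\begin{equation}\label{expand}
\begin{split}
&\prod_{j\leq r}\mathcal L(1+z_j,\chi_j)\prod_{j\leq r-2}L(1+z_j+z_{j+2},\chi_j\chi_{j+2})\\
&\times\sum_{\Lambda,\Lambda'}\sum_{\mathbf m}\frac{(\Delta^0+\Delta^1_k+\Delta^2_k)(m_1m_3T_\Lambda,m_2m_4T_{\Lambda'})}{\bM^{1/2}}\prod_{j\leq r}\frac{\chi_j(m_jM_j)}{(m_jM_j)^{1/2+z_j}}.
\end{split}
\end{equation}
The term $\Delta^0$ vanishes unless $m_1m_3=m_2m_4$. An isometry $\Lambda\to\Lambda'$ is complex linear or antilinear, so it is one of the eight isometries of $\Z[i]$. Hence $M=M'$ and $\sum_{\Lambda'}\Delta^0=1$. For $r=4$ put $z=\sum z_j$ and $\chi=\prod\chi_j$. Ramanujan's identity and \eqref{count} evaluate the sums over $\mathbf m$ and $\Lambda$ as
$$\frac{\prod_{i\in\{1,3\},\,j\in\{2,4\}}L(1+z_i+z_j,\chi_i\chi_j)}{L(2+z,\chi)}\cdot\frac{L(2+z,\chi)}{L(3+z,\chi\chi_{-4})}.$$
Thus $\Delta^0$ contributes exactly $\mathcal Z(\mathbf z)$ to \eqref{expand}. For $r\leq3$ this is immediate.

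From now on $H=1$ if $r\leq3$, and sums over $k$ run over even integers. Let $\Psi$ be supported in $[K,K+H]$ with $\Psi^{(j)}\lle H^{-1}(K^\varepsilon/H)^j$. For $H=1$ such a function can pick out a single weight. Let $N_j\gg1$ and
\begin{equation}\label{W}
W=\prod_{i<j\leq r}(\theta_{m_i}-\theta_{m_j})W_0,\qquad W_0\text{ flat with support in }m_j\asymp N_j.
\end{equation}
For $i=1,2$ and given indices $M,M'$ put
$$\Sigma^i=\frac1{\bM^{3/2}}\sum_{\Lambda,\Lambda'}\sum_{\mathbf m}\frac{W(\mathbf m)\prod_j\chi_j(m_j)}{(m_1\cdots m_r)^{1/2}}\sum_k\Psi(k)\Delta^i_k(m_1m_3T_\Lambda,m_2m_4T_{\Lambda'}).$$

\begin{prop}\label{key}
Summing over all $M,M'$ with $N_jM_j\lle K$ for $j\leq r$, we have
$$\sum_{M,M'}\big(|\Sigma^1|+|\Sigma^2|\big)\lle K^{r-7/2}H^{-3/2}.$$
\end{prop}

This is proved in Section \ref{sec7}. To see that it implies Theorem \ref{thm1}, let
$$P(\mathbf z)=\prod_jz_j^2(z_j^2-1)\prod_{i<j}(z_i^2-z_j^2),$$
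$$f(\mathbf z)=\sum_k\Psi(k)\sum_F\omega_{F,k}\prod_j\gamma_j(z_j)L(\tfrac12+z_j,F\times\chi_j).$$
The function $Pf$ is entire and even in each variable. So for $|w_j|=j/\log K$ and large $A$,
$$P(\mathbf w)f(\mathbf w)=\frac1{(2\pi i)^r}\int_{\Re z_j=A}P(\mathbf z)f(\mathbf z)\prod_j\frac{2z_j\,dz_j}{z_j^2-w_j^2}.$$
We insert \eqref{expand} and note that $\gamma_j(z)\ll K^{\Re z}e^{-|\Im z|}$ away from the poles.

In the diagonal term, $P\mathcal Z\prod\gamma_j$ is holomorphic if all $\Re z_j>-2$ and $\Re\sum z_j>-2$. We move all contours to $\Re z_j=\varepsilon$ and then $z_1$ to the line $-3/2$. In the two residues we move $z_2$ to $-3/2$, and so on. The result is $P(\mathbf w)\sum_k\Psi(k)\mathcal M_k(\mathbf w)+O(K^{-3/2+\varepsilon})$.

In the other two terms we write
$$\prod_{i<j}(z_j-z_i)\prod_jm_j^{-z_j}=\prod_{i<j}(\theta_{m_i}-\theta_{m_j})\prod_jm_j^{-z_j}$$
and insert a smooth dyadic partition of unity \emph{before} differentiating. If $N_jM_j>K^{1+\varepsilon}$, we move $z_j$ far to the right and get a negligible contribution. Otherwise we take $\Re z_j=\varepsilon$, truncate at $|z_j|\leq K^\varepsilon$, and absorb the $\gamma_j(z_j)$ into $\Psi$. Now Proposition \ref{key} applies.

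Since $|P(\mathbf w)|\gge1$, we obtain $f(\mathbf w)-\sum_k\Psi(k)\mathcal M_k(\mathbf w)\lle K^{r-7/2}H^{-3/2}$ on the torus $|w_j|=j/\log K$. By Cauchy's formula the same holds at $\mathbf w=0$, and this is Theorem \ref{thm1}.

\section{Interlude: Bessel and Legendre functions}

We begin with two averages over the weight.

\begin{lemma}\label{aver}
{\rm (a)} The sum $\sum_k\Psi(k)(-1)^{k/2}J_\ell(x)$ is $\lle K^{1/6}x^{-1/2}$. It is negligible for $x\leq K^{1-\varepsilon}H$.

{\rm (b)} There are functions $G_T\lle T^{-1}(K+T)^{-1}$, supported in $1+|t|\asymp T$, such that
$$\sum_k\Psi(k)\mathcal J_\ell(s^2I)=\sum_{T=1,2,4,\ldots}\int G_T(t)s^{2it}\,dt.$$
For $s\gg K$ we may, with a negligible error, keep only those $T$ with $T\lle s$ and $\min(T/K,K/T)\lle1/H$.
\end{lemma}

\textbf{Proof.} (a) The first bound follows from $J_\ell(x)\ll\min(\ell^{-1/3},|x^2-\ell^2|^{-1/4})$. For the second we may assume $H\geq 10K^{\varepsilon/2}$. We use
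$$J_\ell(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{i\ell\phi-ix\sin\phi}d\phi-\frac1\pi\int_0^\infty e^{-\ell t-x\sinh t}dt.$$
The $k$-sum makes the second integral negligible, and it restricts the first smoothly to $|\phi\pm\pi/2|\leq K^{\varepsilon/2}/H$. There the phase has derivative $\asymp K$, and we integrate by parts.

(b) By \cite[6.574.2, 3.621.1]{GR}, as in \cite[Section 7]{Bl},
$$\mathcal J_\ell(s^2I)=\frac1{2\pi}\int_{\mathbb R}\frac{(4\pi s)^{2it}\,\Gamma(\ell-it)}{(1+2it)\Gamma(\ell+1+it)}dt.$$
Insert a dyadic partition of unity. The $t$-derivative of the phase is $2\log(4\pi s/|\ell+it|)+o(1)$, so partial integration gives $T\lle s$. Let $\lambda=\min(T/K,K/T)$ and $T\geq K^\varepsilon$. The $k$-derivative of the phase is $-2\arg(\ell+it)+o(\lambda)$, which has distance $\gg\lambda$ from $\pi\Z$. Its $j$-th derivative in $k$ is $O(\lambda K^{1-j})$ for $j\geq2$. Poisson summation over even $k$ and partial integration give $\lambda\lle1/H$. \qed\\

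Next we study the Fourier transform of $\mathcal J_\ell$. Write $(m,m',n,n')=(m_1,m_2,m_3,m_4)$, $N=N_1$ and $N'=N_2$. Much as in \cite{BD}, we combine the lattices and the modulus into the single matrix
$$E=G\,C^{\rm adj}G'^\top=\begin{pmatrix}e_1&e_2\\e_3&e_4\end{pmatrix},\qquad\|E\|^2=\sum e_j^2 .$$
For either choice of sign put
$$c=\pm q_0^2\det C,\qquad X=2q_0^2\bM nn',$$
$$a=q_0^4\|E\|^2+2q_0^2\bM c,\qquad b=q_0^4\|E\|^2-2q_0^2\bM c.$$
Then $a$ and $b$ are the two numbers $q_0^4((e_1\pm e_4)^2+(e_2\mp e_3)^2)$. So $ab=0$ exactly if $E$ is a multiple of an orthogonal matrix, and in this case we call $C$ \emph{conformal}.

The eigenvalues of $P=mm'nn'T_\Lambda C^{-1}T_{\Lambda'}C^{-\top}$ satisfy
$$2s_1s_2=mm'X/|c|,\qquad s_1^2+s_2^2=mm'(nn'b+Xc)/c^2.$$
Since we may assume $s_1,s_2\gg K$, our standing assumptions are
\begin{equation}\label{sizes}
c\ll XNN'K^{-2},\qquad X\lle K^{r-2},\qquad\varrho:=\bM NN'K^{-2}\lle1.
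\end{equation}
For integers $h,h'$ define
$$\mathcal I_W=\frac1{|\det E|^{3/2}}\iint\frac{W(m,m',n,n')}{(mm'nn')^{1/2}}\sum_k\Psi(k)\mathcal J_\ell(P)\,e\Big(\frac{mh+m'h'}c\Big)dm\,dm',$$
and define $y,\vartheta,\mathcal A$ by
\begin{equation}\label{y}
hh'=nn'b+yc=nn'a-(2X-y)c,
\end{equation}
$$\vartheta=\Big(\frac{|y|}X+\frac1{K^2}\Big)^{1/2},\qquad\mathcal A=\frac1{\varrho X^2(K\vartheta)^{3/2}}.$$
Changing the signs of $c,h,h'$ leaves $\mathcal I_W$ unchanged and replaces $y$ by $2X-y$. So it is enough to consider $y\leq X$. For any $W_1$, partial integration gives
\begin{equation}\label{parts}
\mathcal I_{(\theta_{m'}-\theta_m)W_1}=(\theta_h-\theta_{h'})\mathcal I_{W_1},\qquad nn'\mathcal I_{(\theta_n-\theta_m)W_1}=(\theta_n+\theta_h)(nn'\mathcal I_{W_1}).
\end{equation}
The second identity also holds with $\theta_{n'}$ for $\theta_n$, and with $\theta_{m'},\theta_{h'}$ for $\theta_m,\theta_h$.

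\begin{lemma}\label{fourier}
Assume \eqref{W}, \eqref{sizes} and $y\leq X$.

{\rm (a)} $\mathcal I_W$ vanishes if $h=h'=0$. It is negligible unless
\begin{equation}\label{range}
\vartheta\lle1/H,\qquad h\lle X\vartheta N'/K,\qquad h'\lle X\vartheta N/K.
\end{equation}

{\rm (b)} Suppose that $ab\neq0$ or $\vartheta\geq K^{-1/2}$. Then $\mathcal I_W\lle\mathcal A$. For $hh'\neq0$, up to a negligible error, $\mathcal I_W/\mathcal A$ is a sum of $\lle1$ terms $(\theta_h-\theta_{h'})\mathcal F_{n,n',y}(c,h,h')$. Each $\mathcal F_{n,n',y}$ is flat, uniformly in $n,n',y$, and is supported in a dyadic box within \eqref{sizes} and \eqref{range}.

{\rm (c)} Fix $b,c$ with $ab\neq0$. For any flat $W_1$ supported in $m_j\asymp N_j$, the restriction of $\mathcal I_{W_1}/\mathcal A$ to $y=0$ is flat in $n,n',h$ in the range \eqref{range}.
\end{lemma}

\textbf{Proof.} The vanishing follows from \eqref{parts}. By partial integration we may assume $h,h'\ll K^{O(1)}$.

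Let $\mathsf P_j,\mathsf Q_j$ be the Legendre functions, $x_j=4\pi s_j$ and $R^2=x_1^2+x_2^2-2\tau x_1x_2$. Gegenbauer's addition theorem gives
$$J_\ell(x_1)J_\ell(x_2)=\frac{\sqrt{x_1x_2}}\pi\int_{-1}^1\mathsf P_{k-2}(\tau)\frac{\sin R}Rd\tau .$$
Since $\int_0^{\pi/2}\sin(R\sin\phi)\sin\phi\,d\phi=\frac\pi2J_1(R)$, it follows that
$$\mathcal J_\ell(P)=\frac{\sqrt{x_1x_2}}2\int_{-1}^1\mathsf P_{k-2}(\tau)\frac{J_1(R)}Rd\tau.$$
As $\mathsf P_{k-2}$ is even, we may take $R=4\pi\sqrt{mm'\rho}$ with $\rho=(nn'b+(1+\tau)Xc)/c^2\geq0$. For $z,z'$ in the upper half plane we have
$$\int_0^\infty\!\!\int_0^\infty\sqrt{mm'}J_1(4\pi\sqrt{mm'\rho})e(mz+m'z')\,dm\,dm'=\frac{\sqrt\rho}{8\pi^3(zz'-\rho)^2},$$
\begin{equation}\label{lower}
|zz'-\rho|\geq|z|\,\Im(z'-\rho/z)\geq\max\big(\Im z\,\Im z',\,2(\rho\,\Im z\,\Im z')^{1/2}\big).
\end{equation}
By Fourier inversion,
$$W=\frac{mm'}{NN'}\iint W^*(x,x';n,n')\,e\Big(\frac{m(x+i)}N+\frac{m'(x'+i)}{N'}\Big)dx\,dx',$$
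where $W^*$ is flat in $n,n'$ and decays rapidly beyond $|x|+|x'|=K^\varepsilon$. Take $z=h/c+(x+i)/N$ and $z'=h'/c+(x'+i)/N'$. Then $zz'-\rho=(\zeta-\tau)X/c$, where
$$1+\zeta=\frac1X\Big(y+\frac{h(x'+i)}{N'}+\frac{h'(x+i)}N+\frac{c(x+i)(x'+i)}{NN'}\Big),$$
and $\zeta\notin[-1,1]$ by \eqref{lower}. Neumann's formula $2\mathsf Q_j(\zeta)=\int_{-1}^1\mathsf P_j(\tau)(\zeta-\tau)^{-1}d\tau$ now yields
\begin{equation}\label{legendre}
\mathcal I_W=\frac{\rm const}{\bM NN'X^2}\iint W^*(x,x';n,n')\kappa(\zeta)\,dx\,dx',\qquad\kappa=\sum_k\Psi(k)\mathsf Q_{k-2}'.
\end{equation}

Write $\zeta=\cosh\mu$ with $\Re\mu>0$, and let $\delta=\min(1,|\sinh\mu|)$. By \cite[8.715.2]{GR},
$$\mathsf Q_j(\zeta)=e^{-(j+1)\mu}\int_0^\infty\frac{e^{-(j+1)t}\,dt}{\sqrt{(1-e^{-t})(1-e^{-2\mu-t})}},$$
and here $|1-e^{-2\mu-t}|\gg|1-e^{-2\mu}|\asymp\delta$. Therefore
\begin{equation}\label{kappa}
\kappa^{(j)}(\zeta)\lle\frac{K^{1/2}}{\delta^{3/2}}\Big(\frac K\delta\Big)^j\Big(1+\frac1{K\delta}\Big)^{j+1}e^{-K\Re\mu/2}.
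\end{equation}
Repeated summation by parts in $k$ shows that $\kappa$ is negligible unless $\delta\lle1/H$. By \eqref{lower} we have $\delta\geq K^{-O(1)}$, so we may truncate \eqref{legendre} at $x,x'\lle1$.

Let $S=(|h|/N'+|h'|/N)/X$. From $hh'\geq-|yc|$ and \eqref{sizes} we get
$$S\leq|\Im\zeta|+O(K^{\varepsilon-1}\vartheta),\qquad1+\zeta-y/X\lle S+K^{-2},\qquad\delta^2\lle\vartheta^2+S.$$
Since $\sinh\Re\mu\geq|\Im\zeta|/\delta$, the bound \eqref{kappa} is negligible unless $S\lle\vartheta/K$. This gives the last two conditions in \eqref{range}. They imply that $1+\zeta-y/X$ and its derivatives under $\theta_c,\theta_h,\theta_{h'}$ are $\lle\vartheta/K$.

For (b) we use \eqref{parts} to write $\mathcal I_W=(\theta_h-\theta_{h'})\mathcal I_{W_1}$, and we insert a dyadic partition of unity before differentiating. We must show that the truncated integral \eqref{legendre} for $W_1$ is $\mathcal A$ times a flat function of the independent variables $c,h,h'$. Let $\varepsilon_1$ be a large multiple of $\varepsilon$.

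Suppose first that $\vartheta\geq K^{\varepsilon_1-1}$, so that $1+\zeta\sim y/X$. If $y<0$, then $\Re\mu\gg\min(1,\vartheta)$ and $\kappa$ is negligible. If $y>0$, then $\delta\asymp\vartheta$, and so $\vartheta\lle1/H$. Moreover \eqref{y} gives $hh'\geq y|c|$ for both signs of $c$. On a dyadic box containing such a point, $h$ and $h'$ have the same sign and $|h|/N'+|h'|/N\gg K\vartheta|c|/(NN')$. Hence $\Im\zeta\neq0$ on the whole box, and \eqref{kappa} gives the claim.

Now suppose that $\vartheta<K^{\varepsilon_1-1}$. Then $\vartheta\lle1/H$ trivially, which completes (a). Let $ab\neq0$. By \eqref{sizes} and \eqref{range} we have $|hh'|+|yc|\lle nn'$. Regarding $a,b$ as functions of $c,h,h'$ through \eqref{y}, we may therefore insert flat cut-offs that restrict to $a,b\geq1/2$. Then $\zeta\notin[-1,1]$, and \eqref{lower} gives $|1+\zeta|\gg(X\bM NN')^{-1/2}\gge K^{-2}$. So $K^{-1}\lle\delta\lle K^{-1}$, and \eqref{kappa} again gives the claim. If $y=0$, the derivatives of $\zeta$ under $\theta_n,\theta_{n'}$ are also $\lle K^{-2}$, which proves (c). \qed

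\section{Symplectic exponential sums}

Let $T=nT_\Lambda$, $Q=n'T_{\Lambda'}$ and $\fc=\det C$, and let $d$ be the content of $C$. For $(S,S')\in X(C)$ put $\xi=\tr ST$ and $\eta=\tr S'Q$. The following lemma describes the distribution of $(\xi,\eta)$ modulo $1$.

\begin{lemma}\label{exp}
{\rm (a)} We have $|X(C)|\leq d|\fc|$ and $\xi,\eta\in d\fc^{-1}\Z$. For $(u,\fc)=1$ the map $(S,S')\mapsto(uS,\bar uS')$ permutes $X(C)$.

{\rm (b)} The number $t=\fc\xi\eta-nn'\|E\|^2/\fc$ is an integer. If $p\,\|\,\fc$ and $\xi,\eta$ are $p$-integral, then $t^2\equiv(2nn'\bM)^2\pmod p$.

{\rm (c)} Let $\fc nn'\bM\ll K^{O(1)}$. A point of order $q$ in $(\mathbb Q/\Z)^2$ equals $(\xi,\eta)$ for $\lle(d,nn'\bM)|\fc|/q$ elements of $X(C)$.

{\rm (d)} Let $C$ be conformal, and let $\psi$ be a character modulo $\fc$ of conductor $f$. Then
$$\widehat{\Kl}(\psi):=\frac1{\varphi(|\fc|)}\sideset{}{^*}\sum_{l\,(\fc)}\bar\psi(l)\Kl(Q,lT;C)\ll\frac{d|\fc|}{f^{1-\varepsilon}g},$$
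where $g$ is the product of the primes $p\nmid2\bM$ with $d_p=f_p>1$ and $\fc_p=d_p^2$. Moreover $\widehat{\Kl}(\psi)=0$ unless $f^2\mid\fc$.
\end{lemma}

\textbf{Proof.} The set $X(C)$ is the product of its analogues over $\mathbb Q_p$, so we argue locally. If $p\nmid d$, we may assume $C={\rm diag}(1,\fc)$. Then $S={\rm diag}(0,x/\fc)$ and $S'={\rm diag}(0,\bar x/\fc)$ with a unit $x$. If $p\mid d$, then $S$ is any symmetric matrix with $CS\in{\rm GL}_2(\Z_p)$, and $S'=C^{-\top}S^{-1}C^{-1}$. Part (a) follows from this and the Smith normal form. By (a), the assertions in (b) do not depend on the representatives of $\xi,\eta$.

(b) Let $p\nmid d$, and let $t_j,\mathsf q_j$ be the entries of $T,Q$. Then $\xi=t_4x/\fc$ and $\eta=\mathsf q_4x^{-1}/\fc$, so $t=-2t_2\mathsf q_2-\fc t_1\mathsf q_1$. If $p$ divides $\fc$, $t_4$ and $\mathsf q_4$, this gives $t^2\equiv4\det T\det Q\pmod p$. For $p\mid d$ we use the identity $\tr A\tr B-\tr AB=\tr A^{\rm adj}B$ with $A=TS$ and $B=S^{-1}C^{-1}QC^{-\top}$. It gives
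$$t=\det(CS)\tr\big((CS)^{-\top}T^{\rm adj}(CS)^{-1}Q\big)\in\Z_p.$$

(c) By (a), the $\varphi(q_p)$ points $(u\xi,\bar u\eta)$ have fibres of equal size. So the local fibre has at most $d_p\fc_p/\varphi(q_p)$ elements. It remains to prove, for $p\mid d$, the alternative bound $O(v\,(nn'\bM)_p\fc_p/q_p)$, where $p^v=(\fc nn'\bM)_p$.

By symmetry we may take a representative with $|\eta|_p=q_p$. The size of the fibre is the measure of the corresponding set of $S\in\fc^{-1}{\rm Sym}_2(\Z_p)$. Substitute
$$nGSG^\top=\begin{pmatrix}s_0+s_1&s_2\\s_2&s_0-s_1\end{pmatrix},\qquad dS\ll(nM)_p^3\,ds_0\,ds_1\,ds_2.$$
The first condition is $2s_0\in\xi+\Z_p$. After multiplication by the unit $\fc\det S$, the second says that $\fc\eta\det S$ plus a linear form in $S$ lies in $\Z_p$. For fixed $s_0$ this reads
$$\frac{\fc\eta}{(nM)^2}\big((s_1-a_1)^2+(s_2-a_2)^2\big)\in a_3+\Z_p,$$
where $s_1,s_2,a_1,a_2\in p^{-O(v)}\Z_p$. A congruence $x_1^2+x_2^2\equiv a\pmod{p^j}$ has $O((j+1)p^j)$ solutions. So these $(s_1,s_2)$ have measure $\ll v\,(nM)_p^{-2}\fc_p/q_p$, as required.

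(d) By (a) we have $\widehat{\Kl}(\psi)=\sum_{X(C)}\mathfrak g(\xi)\mathfrak g(\eta)$, where $\mathfrak g(\xi)$ is the mean of $\bar\psi(l)e(l\xi)$ over the units $l$. At a prime $p\mid f$, the local factor of $\mathfrak g(\xi)$ vanishes unless $\xi$ has exact denominator $f_p$. In that case it is $\psi_p(f_p\xi)$ times a constant of modulus $f_p^{1/2}/\varphi(f_p)$. This gives the bound without $g$. Since $\|E\|^2=2\bM|\fc|$, part (b) shows $\fc\xi\eta\in\Z$, and so $f^2\mid\fc$.

Finally let $p\mid g$. Then $\Sigma=f_pGSG^\top$ runs over the invertible symmetric matrices modulo $f_p$. We have $f_p\xi=n\tr\Sigma$, and $f_p\eta$ is a fixed unit times $n'\tr\Sigma/\det\Sigma$. So the local factor is
$$\ll\frac1{f_p}\Big|\sum_\Sigma\psi_p(\tr\Sigma)^2\bar\psi_p(\det\Sigma)\Big|\leq\Big|\sum_{s_1,s_2\,(f_p)}\bar\psi_p(1-s_1^2-s_2^2)\Big|=f_p.$$
The last step follows on expanding $\bar\psi_p$ into additive characters and evaluating two quadratic Gauss sums. The previous local bound was $f_p^2$, so we have saved at least $p$. \qed

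\section{A bilinear form in determinants}

Young's large sieve \cite[Theorem 1.3]{Yo} states that for all complex numbers $\alpha_{a,b}$,
\begin{equation}\label{young}
\sum_{q\leq Q}\ \sideset{}{^*}\sum_{\chi\,(q)}\Big|\sum_{\substack{ab\leq N\\(a,b)=1}}\alpha_{a,b}\chi(a)\bar\chi(b)\Big|^2\ll(Q^2+N)^{1+\varepsilon}\sum|\alpha_{a,b}|^2.
\end{equation}
We need a consequence that is independent of the choice of coordinates and allows imprimitive vectors. For a finite family of non-zero vectors $u\in\Z^2$ (repetitions allowed) with coefficients $\alpha_u$, put
$$\|\alpha\|^2=\sum_{L}\Big(\sum_{u\in L}|\alpha_u|\Big)^2,$$
where $L$ runs over the lines through $0$. All integers in this section are $O(K^{O(1)})$.

\begin{lemma}\label{bilinear}
Let $|\cdot|$ be a Euclidean norm on $\mathbb R^2$ whose unit ball has area $\pi$. Let $u$ and $v$ run over families of multiples of primitive vectors of norm at most $U$ and $V$, respectively. Let $\psi_1,\psi_2$ be Dirichlet characters of bounded modulus, and let $\mathcal F$ be flat with support in $|h|\asymp P$, $|h'|\asymp P'$. Then, uniformly in the norm,
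$$\sum_{u,v}\alpha_u\beta_v\sum_{hh'=\det(u,v)}\psi_1(h)\psi_2(h')(\theta_h-\theta_{h'})\mathcal F(h,h')\lle(P+P'+U+V)\|\alpha\|\|\beta\|.$$
\end{lemma}

\textbf{Proof.} Suppose that the sum is split into blocks such that each $u$ and each $v$ occurs in $\lle1$ of them. By the Cauchy--Schwarz inequality it is then enough to treat each block. In particular, M\"obius inversion removes any condition that an integer attached to $u$ be coprime to an integer attached to $v$. We may assume $h>0$ and $P,P'\gg1$. We make four reductions, none of which increases $P$, $U$ or $V$.

\emph{Size of the determinant.} Let $g,g'$ be the contents of $u,v$. After a dyadic subdivision we have $g\asymp G$, $g'\asymp G'$, $|u|\asymp GU$ and $|v|\asymp G'V$. The lines through $u$ and $v$ make an angle $O(\sigma)$, where $\sigma=PP'/(GG'UV)$. If $\sigma<1$, we split into sectors of angle $O(\sigma)$. In each sector we change the norm by an area-preserving map that contracts the bisector by $\sigma^{1/2}$. Thus we may assume $GG'UV\ll PP'$.

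The weight equals $\theta_h[\mathcal F(h,\det(u,v)/h)]$. Fourier inversion in $u/(GU)$ and $v/(G'V)$ now replaces it, at a cost $\lle1$, by $w(h)=\theta_hw_0(h)$ with $w_0$ flat and supported in $h\asymp P$.

\emph{Contents.} Write $\det(u,v)=gg'm$. Its divisors are uniquely of the form $h=\delta\delta'h_1$ with
$$\delta\mid g,\qquad\delta'\mid g',\qquad h_1\mid m,\qquad(\delta'h_1,g/\delta)=(h_1,g'/\delta')=1.$$
We attach $\delta$ to $u$ and $\delta'$ to $v$, restrict them dyadically, and separate them from $h_1$ by Mellin inversion of $w_0$. This replaces $P$ by a number $\gg P/(GG')$. So we may assume that $u,v$ are primitive and
\begin{equation}\label{UV}
UV\ll PP',
\end{equation}
at the price of a condition $(h,R_uR_v)=1$ with integers $R_u,R_v$ attached to $u,v$.

\emph{The character $\psi_2$.} Let $k_2$ be its modulus, and fix $h_0=(h,k_2^\infty)$ in one of $\lle1$ ways. We have $h_0\mid\det(u,v)$ exactly if the lattices $\Z u+h_0\Z^2$ and $\Z v+h_0\Z^2$ coincide. We split into blocks accordingly and use a basis of the common lattice. This divides the determinant, $P$, $U^2$ and $V^2$ by $h_0$, and so it preserves \eqref{UV}. Now $\psi_2(h')=\psi_2(\det(u,v))\bar\psi_2(h)$, and the first factor is constant once $u,v$ are fixed modulo $k_2$. Only a character $\psi(h)$ of bounded modulus remains.

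\emph{Coordinates.} In a reduced basis we have $|u_1u_2|\ll U^2$ and $|v_1v_2|\ll V^2$. There are $O(1+V^2)$ primitive vectors of norm $O(V)$. So the $u$ on a coordinate axis contribute trivially $\lle(P+V)\|\alpha\|\|\beta\|$, and similarly for $v$. For the other terms we split into blocks according to $e_j=(u_j,v_j)$. We remove the factor $e_1e_2$ from the determinant in the same way as the contents. This divides $U^2$ and $V^2$ by $e_1e_2$, and $P$ by at most $e_1e_2$, so \eqref{UV} persists. The new determinant is coprime to $u_1u_2v_1v_2$. Hence we may assume $u_1u_2\mid R_u$ and $v_1v_2\mid R_v$.

We now proceed as in \cite{CIS,Yo}: we detect $h\mid u_1v_2-u_2v_1$ by characters and sort them by conductor. Put $R=R_uR_v$. For $q\ll P$ coprime to $R$, the coefficient of $\sum^*_{\chi\,(q)}\chi(u_1v_2)\bar\chi(u_2v_1)$ is the sum of $\psi(h)w(h)/\varphi(h)$ over $h$ with $q\mid h$ and $(h,R)=1$. It equals
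$$\frac{\psi(q)}{\varphi(q)}\int_{(1)}\frac{\tilde w(s)}{q^s}L(1+s,\psi)\prod_{p\mid R}\Big(1-\frac{\psi(p)}{p^{1+s}}\Big)\prod_{p\nmid qR}\Big(1+\frac{\psi(p)}{(p-1)p^{1+s}}\Big)\frac{ds}{2\pi i}.$$
Since $\tilde w(0)=0$, we may move to $\Re s=-1+\varepsilon$, where the expression is $\lle1/P$. After expanding both products, the variables $u,v,q$ are linked only by coprimality conditions. These are removed by M\"obius inversion and Cauchy--Schwarz as before. By \eqref{young} the total is
$$\lle P^{-1}(P+U)(P+V)\|\alpha\|\|\beta\|,$$
and \eqref{UV} completes the proof. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec7}

By Section \ref{sec3} it remains to prove Proposition \ref{key}. For $r=4$ note that $K^{-1}\leq H^{-1}\leq K^{1/2}H^{-3/2}$.

\subsection{The rank 1 term}
Write $L=m_1m_3$ and $L'=m_2m_4$. Then $s=L|v|^2=L'|u|^2$ with primitive vectors $v\in\Lambda$ and $u\in\Lambda'$. The Bessel argument is $x_0/c$, where $x_0=4\pi LL'\bM/s$.

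Let $r\geq3$. By Lemma \ref{aver}(a), the sum of $(-1)^{k/2}\Psi(k)c^{-3/2}H^\pm J_\ell$ over $k$ and $c$ is $\lle K^{1/6}(KH)^{-3/2}x_0$. Let $e$ be the content of $v$ in $\Z^2$. Then $M=eM_*$ with an integer $M_*$, and $v$ is primitive in at most $e$ lattices of index $M$. Put $L_*=Le^2$, and define $e',M_*',L_*'$ in the same way. We have $[L_*,L_*']\mid s$ and $L_*L_*'\lle K^r(M_*M_*')^{-2}$. Hence
\begin{align*}
\sum_{M,M'}|\Sigma^1|&\lle\frac{K^{1/6}}{(KH)^{3/2}}\sum_{M_*,M_*'}\frac1{(M_*M_*')^{1/2}}\sum_{L_*,L_*'}\ \sum_{[L_*,L_*']\mid s}\frac{(L_*L_*')^{1/2}}{s^{3/2}}\\
&\ll\frac{K^{1/6}}{(KH)^{3/2}}\sum_{M_*,M_*'}\frac1{(M_*M_*')^{1/2}}\sum_{L_*,L_*'}\frac{(L_*,L_*')^{3/2}}{L_*L_*'}\lle\frac{K^{1/6+r/4}}{(KH)^{3/2}}.
\end{align*}
This suffices, since $1/6+r/4<r-2$.

Let $r=2$. Since $x_0/c\gg K$, we have $c,u,v\lle1$ and $N_1,N_2\gg K$. Fix $c,u,v$. Then $(m_1,m_2)$ is an integer $g$ times a fixed pair, and $H^\pm$ is a sum of $\lle1$ terms $e(g\beta)$. So we need to bound
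$$K^{-1/2}\sum_gw(g)e(g\beta)\frac{J_\ell(\lambda g)}g,$$
where $\lambda\lle1$ and $w$ is flat with support in a dyadic interval with $g\gge K$. Poisson summation leaves $\lle1$ non-negligible frequencies. By \cite[6.623.3]{GR} we have $|\int_0^\infty J_\ell(\lambda x)e(\xi x)\,dx/x|\leq1/\ell$ for all real $\xi$. After Fourier inversion of $w$, this gives $\Sigma^1\lle K^{-3/2}$.

\subsection{Conformal moduli}
Here we treat the conformal $C$ in $\Sigma^2$ for $r\geq3$. Write $\fc=|\det C|$, $\fe=|\det E|=\bM\fc$ and $\bN=N_1\cdots N_r\lle K^r\bM^{-2}$.

The map $E/d$ is complex linear or antilinear, and it sends $G'^{-\top}\Z^2=i\Lambda'/M'$ into $\Z[i]$. Since $\Z[i]\Lambda'=\Z[i]$, it follows that $dM'\mid E$. Likewise $dM\mid E$, so $d^2[M,M']^2\mid\fe$. For given $M,M',\fe$ there are $\lle1$ matrices $E$, and hence $\lle\bM$ triples $(\Lambda,\Lambda',C)$.

We apply Lemma \ref{aver}(b) with $s^2=m_1\cdots m_r\bM/\fc$ and fix $T$. We may assume
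\begin{equation}\label{esize}
\fe\lle\bN\bM^2(K+T)^{-2}.
\end{equation}
Split each $m_j$ into its part dividing $\fc^\infty$ and its part coprime to $\fc$. By Lemma \ref{exp}(a) and Mellin inversion,
\begin{multline*}
\sum_{\mathbf m}\frac{W(\mathbf m)\prod_j\chi_j(m_j)}{(m_1\cdots m_r)^{1/2-it}}\Kl(m_2m_4T_{\Lambda'},m_1m_3T_\Lambda;C)\\
=\sum_{\psi\,(\fc)}\int_{\Re s_j=2}\widetilde W\big((s_j-\tfrac12+it)_j\big)\mathcal D_\psi(\mathbf s)\prod_jL(s_j,\chi_j\psi)\frac{d\mathbf s}{(2\pi i)^r}.
\end{multline*}
Here $\mathcal D_\psi$ is a Dirichlet series over $m_j\mid\fc^\infty$ with coefficients $\widehat{\Kl}(\psi)\prod\chi_j(m_j)$. For $\Re s_j\geq\varepsilon$, Lemma \ref{exp}(d) gives $\mathcal D_\psi\lle d\fc/(fg)$. We move the $s_j$ one after the other to the line $1/4$.

For $O(1)$ characters $\psi$ we cross a pole at some $s_j=1$. By \eqref{W}, $\widetilde W$ is divisible by $\prod_{i<j}(s_i-s_j)$. So the residue has no pole in the other variables, and we move these to the line $\varepsilon$. The residue is negligible unless $t\lle1$, and by \eqref{esize} it is $\lle d\fc N_j\bN^{-1/2}\lle d\fe^{1/2}/M_0$. All residues together contribute
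$$\lle\frac1K\sum_{M,M',d}\ \sum_{d^2[M,M']^2\mid\fe}\frac{d\bM}{M_0\fe}\lle\frac1K\sum_{M,M',d}\frac1{d[M,M']}\lle\frac1K.$$

On the new lines we use
$$\sideset{}{^*}\sum_{\chi\,(q)}\int_{-T}^T|L(\tfrac14+it,\chi)|^r\,dt\ll(qT)^{1+r/4+\varepsilon}.$$
This follows from the classical fourth moment bound \cite[Chapter 10]{Mo}, the functional equation and H\"older's inequality. The integrals therefore contribute
$$\lle\frac{T^{r/4}}{(K+T)\bN^{1/4}}\sum_{M,M',d,f}\sum_\fe\frac{df}{g\fe^{1/2}}.$$
Let $gg'$ be the product of all $p\nmid2\bM$ with $d_p=f_p>1$. By Lemma \ref{exp}(d), $\fe$ is divisible by $R=g'\,[d^2[M,M']^2,\bM f^2]$. Summing over $\fe$ in the range \eqref{esize} gives
$$\lle\frac{(TK)^{r/4}}{(K+T)^2}\sum_{M,M',d,f,g}\frac{\bM^{1/2}df}{gR}.$$
Each term satisfies
$$\frac{\bM^{1/2}df}{gR}\leq\frac1{gg'[M,M']}\prod_{p\nmid\bM}\frac{\min(d_p,f_p)}{\max(d_p,f_p)}\ll\frac1{\rad(\bM df)},$$
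so the sum is $\lle1$ by \eqref{rad}. The factor in front is $\ll K^{-1/2}$ if $r=3$. If $r=4$, it is at most $\min(T/K,K/T)\lle1/H$. Both bounds suffice.

\subsection{Poisson summation}
It remains to treat the non-conformal $C$ for $r\geq3$, and all $C$ for $r=2$. Define $\nu_{n,n'}$ on $(\mathbb Q/\Z)^2$ by
$$\chi_1(m)\chi_2(m')\Kl(m'n'T_{\Lambda'},mnT_\Lambda;C)=\sum_{\xi,\eta}\nu_{n,n'}(\xi,\eta)e(m\xi+m'\eta).$$
It is a bounded linear combination of translates, by points of order dividing $q_0$, of the counting function in Lemma \ref{exp}(c). Let $(\xi,\eta)=(h/c,h'/c)$ be a point of order $q$ in its support. Then Lemma \ref{exp}(a)--(c) gives
\begin{equation}\label{nu1}
q_0d\mid D:=|c|/q,\qquad y\in\Z,\qquad\nu_{n,n'}(\xi,\eta)\lle D\,(d,nn'\bM).
\end{equation}
For $u,n_1,n_1'$ coprime to $c$ we also have
\begin{equation}\label{nu2}
\nu_{nn_1,n'n_1'}(un_1\xi,\bar un_1'\eta)=\chi_1(un_1)\chi_2(un_1')\nu_{n,n'}(\xi,\eta).
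\end{equation}
By Poisson summation in $m,m'$, the terms under consideration equal
\begin{equation}\label{dual}
\pi^2\sum_{\Lambda,\Lambda',C}\sum_{\pm}\sum_{n,n'}\chi_3(n)\chi_4(n')\sum_{\substack{h,h'\in\Z\\y\leq X}}\nu_{n,n'}\Big(\frac hc,\frac{h'}c\Big)\mathcal I_W.
\end{equation}
Here $\pm$ is the sign in the definition of $c$, terms with $y=X$ have weight $1/2$, and $\chi_j$ is omitted for $j>r$.

If $r=2$, then $X\asymp1$, and $s_1,s_2\gg K$ forces $\|C\|\lle1$ and $\varrho\gg1$. By Lemma \ref{fourier}(a) we have $h,h'\lle\vartheta\lle1$. If $y=0$, this forces $h=h'=0$, and then $\mathcal I_W=0$. The remaining $\lle1$ terms are each $\lle K^{-3/2}$ by Lemma \ref{fourier}(b). This settles $r=2$.

From now on $r\geq3$ and $ab\neq0$. Fix $M,M',d,b,c$. There are $\lle1$ matrices $E$, because $a$ and $b$ are sums of two squares. The content of $E/d$ divides the largest integer $e$ with $d^2e^2\mid b$. The lattice $\Lambda$ contains $d^{-1}E\Z^2$, and for $e_1\mid e_2$ the group $\Z/e_1\times\Z/e_2$ has at most $\sum_{j\mid(M,e_1)}j$ subgroups of index $M$. The same applies to $\Lambda'$. Hence
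\begin{equation}\label{mult}
\#\{(\Lambda,\Lambda',C)\}\lle(M,e)(M',e)\leq M_0\,(\bM,e).
\end{equation}

\subsection{The terms with $y=0$}
Here $hh'=nn'b$, and \eqref{range} gives $1\leq b\lle\varrho XK^{-2}$. Thus $r=4$, $b,d\lle1$ and $\mathcal A\lle K^{-4}$. By \eqref{sizes} and \eqref{mult} there are $\lle K^2/\bM$ triples $(\Lambda,\Lambda',C)$.

Fix one of them. Also fix the signs of $h,h'$ and the parts $n_0,n_0',h_0,h_0'$ of $n,n',h,h'$ that divide $(bc)^\infty$. There are $\lle1$ choices for these. By \eqref{nu1} and \eqref{nu2}, $\nu$ is then a constant of size $\lle(h_0,h_0')\lle(n_0n_0')^{1/2}$, times characters of bounded conductor in the complementary parts $n_1,n_1',h_1,h_1'$. The solutions of $n_1n_1'=h_1h_1'$ are counted by
$$(n_1,n_1',h_1,h_1')=(jl_1l_2,\ jl_3l_4,\ jl_1l_3,\ jl_2l_4)\quad\text{with weight }\mu(j).$$
By \eqref{W} and \eqref{parts} we have $nn'\mathcal I_W=\theta_{l_1}\theta_{l_2}\theta_{l_3}\theta_{l_4}(nn'\mathcal I_{W_1})$ with $W_1$ flat. We insert a dyadic partition of unity in the $l_i$ before differentiating, and we apply Mellin inversion using Lemma \ref{fourier}(c). The sum over $l_i$ produces $s_iL(1+s_i,\psi_i)$, where $\psi_i$ is a character modulo $bc$ of bounded conductor. This function is entire, so we may move to $\Re s_i=-1/2$. The result is
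$$\lle(n_0n_0')^{1/2}\mathcal A\sum_j\Big(\frac{N_3N_4}{n_0n_0'j^2}\Big)^{1/2}\lle K^{-3}\bM^{-1/2}.$$
So the terms with $y=0$ contribute $\lle K^{-1}\sum_{M,M'}\bM^{-3/2}\ll K^{-1}$.

\subsection{The terms with $y\neq0$}
We restrict to $|y|\asymp Y\geq1$. Since $X\lle K^2$, we have $Y/X\ll\vartheta^2\lle Y/X$. By \eqref{sizes}, \eqref{y} and \eqref{range},
\begin{equation}\label{box}
b\lle\varrho Y,\qquad c\ll\varrho X/\bM,\qquad h,h'\lle(XY)^{1/2}/M_0.
\end{equation}
We will show that the contribution, summed over $M,M'$, is $\lle\mathcal T:=\mathcal A\varrho(XY)^{3/2}$. This quantity depends on $M,M'$, but we use it only through the uniform bound
$$\mathcal T\ll K^{-3/2}X\vartheta^{3/2}\lle K^{r-7/2}H^{-3/2}.$$

\emph{Step 1: orbits.} Write $n=n_0n_1$ and $n'=n_0'n_1'$, where $\bn:=n_0n_0'$ divides $c^\infty$ and $l:=n_1n_1'$ is coprime to $c$. Split the support of $\nu_{n_0,n_0'}$ into orbits under $(\xi,\eta)\mapsto(u\xi,\bar u\eta)$. Consider the orbit of $(A/q,B/q)$, where $(A,B,q)=1$, and let $D=|c|/q$. By \eqref{nu2} it contributes to \eqref{dual} the points $(h,h')=D(h_1,h_1')$ with $h_1\equiv un_1A$ and $h_1'\equiv\bar un_1'B\pmod q$ for some unit $u$. Equivalently,
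\begin{equation}\label{orbit}
h_1h_1'\equiv lAB\pmod q,\qquad(h_1,B,q)=(h_1',A,q)=1.
\end{equation}
By \eqref{nu2}, the conductor of $\chi_1\chi_2$ divides $q$. We factor the underlying primitive character as $\psi_1\psi_2$, with conductors coprime to $A$ and to $B$ respectively. Then $\chi_1\chi_2(u)=\psi_1(h_1n_1A)\psi_2(h_1'n_1'B)$. We fix one of the $O(1)$ possible pairs $\psi_1,\psi_2$.

Let $\rho\in[0,D)$ be the residue modulo $D$ of $(D^2AB-\bn b)/c$, which is an integer by \eqref{nu1}. Then
$$\mathfrak a:=(\bn b+c\rho)/D^2$$
is an integer congruent to $AB$ modulo $q$. By \eqref{y}, the congruence in \eqref{orbit} means
\begin{equation}\label{det}
y=l\rho+Dj,\qquad h_1h_1'=l\mathfrak a+jc/D,\qquad j\in\Z.
\end{equation}
Put $\fd=(D^2,c)$. Since $\mathfrak a$ is an integer, we have $\fd\mid\bn b$, and for given $\bn,D,b,c$ there are at most $\fd/D$ values of $\rho$. Each of them determines $AB$ modulo $q$, and hence $\lle1$ orbits.

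\emph{Step 2: the bilinear form.} Let $b_0,c_0$ be the largest divisors of $b,c$ that divide $(D\bn\bM)^\infty$. Fix the tuple
$$\mathbf t=(M,M',n_0,n_0',D,d,b_0,c_0),$$
which determines $\fd$, and fix $\rho$. Detect the coprimality conditions in \eqref{orbit} by M\"obius inversion over $\delta\mid(h_1,B,q)$ and $\delta'\mid(h_1',A,q)$. These two numbers are coprime, so $\delta\delta'\mid(\mathfrak a,q)$. Now \eqref{det} reads
$$\frac{h_1}\delta\cdot\frac{h_1'}{\delta'}=\det(u,v),\qquad u=(l,j),\qquad v=\frac{(-c/D,\mathfrak a)}{\delta\delta'}.$$
The vectors $u$ are indexed by $(n_1,n_1',y)$ with $(l,c_0)=1$. The vectors $v$ are indexed by $\Lambda,\Lambda',C$, the sign, the orbit, and $\delta,\delta'$.

We remove the condition $(l,c/c_0)=1$ as at the beginning of the proof of Lemma \ref{bilinear}. For $hh'\neq0$ we use Lemma \ref{fourier}(b). After dyadic subdivision in $\delta,\delta'$, Mellin inversion of $\mathcal F_{n,n',y}$ separates the variables, and the Mellin transform becomes part of $\alpha_u$. We arrive at $\mathcal A$ times a sum as in Lemma \ref{bilinear}, with
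$$\alpha_u\lle1,\qquad\beta_v\lle D\,(d,\bn\bM),\qquad P,P'\lle\frac{(XY)^{1/2}}{M_0D}.$$

The vectors $u$ lie in the parallelogram $l\ll X/(\bM\bn)$, $l\rho+Dj\ll Y$. We choose the norm so that it is comparable to a disc, whose radius is then $U\asymp(XY/(\bM\bn D))^{1/2}$. On this parallelogram, \eqref{box} gives
$$l\mathfrak a+jc/D=(l\bn b+cy)/D^2\lle XY/(\bM D^2).$$
Let $\bn^*$ be the product of the primes dividing $\bn$ but not $D$. It divides both $c/D$ and $\mathfrak a$. So we may take $V\lle XY/(\bM D^2U\bn^*)$. Altogether
\begin{equation}\label{norm}
P+P'+U+V\lle\frac1{M_0}\Big(\frac{XY\bn}D\Big)^{1/2}\Xi,\qquad\Xi=\frac1{(D\bn)^{1/2}}+\frac1\bn+\frac1{D\bn^*}.
\end{equation}
If $hh'=0$, then $u$ and $v$ lie on the same line, and there are $\lle(XY)^{1/2}/(M_0D)$ such pairs $(h,h')\neq(0,0)$. So these terms trivially satisfy the bound that Lemma \ref{bilinear} and \eqref{norm} give for the others.

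\emph{Step 3: the norms.} Let $g$ be the product of the primes $p\mid D$ with $p\nmid\bn\bM$, $p\,\|\,b_0$ and $p\,\|\,c_0$. Such a prime divides neither $q_0$ nor $q$. In the notation of Lemma \ref{exp}(b) we have $y-X\equiv\pm q_0^2t\pmod p$, so $(y-X)^2\equiv X^2\pmod p$. Hence we may restrict $u$ by the condition that $g$ divides the non-zero integer $y(2X-y)$.

Along each line we use $(\sum_j|x_j|)^2\lle\sum_j|j||x_j|^2$. The line through $u$ corresponds to the ratio $y/l$, and each pair $(l,y)$ belongs to only one $\rho$. Thus
$$\sum_\rho\|\alpha\|^2\lle\sum_{\substack{l,y\\g\mid y(2X-y)}}\gcd(l,y)=:\frac{XY}{\bM\bn}\lambda(g),$$
where the sum is over $l\asymp X/(\bM\bn)$ and $|y|\asymp Y$ with $y\leq X$. By the divisor bound, $\sum_g\lambda(g)\lle1$ for fixed $\bM$ and $\bn$.

The line through $v$ corresponds to the ratio $b/c$. We apply the same inequality with weights $\gcd(b/b_0,c/c_0)$. Let $e_0$ be the largest divisor of $\bM$ with $d^2e_0^2\mid b_0$. By Step 1, \eqref{mult} and \eqref{box},
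$$\sum_\rho\|\beta\|^2\lle\frac\fd D\big(D\,(d,\bn\bM)M_0e_0\big)^2\frac{\varrho^2XY}{\bM b_0c_0}.$$
We now apply Lemma \ref{bilinear} with \eqref{norm} and sum over $\rho$ by Cauchy--Schwarz. The tuple $\mathbf t$ contributes
$$\lle\mathcal T\lambda(g)^{1/2}\,\Pi,\qquad\Pi=\frac1\bM\cdot\frac{(d,\bn\bM)e_0}{b_0^{1/2}}\cdot\Big(\frac\fd{c_0}\Big)^{1/2}\cdot\Xi.$$

\emph{Step 4: the sum over $\mathbf t$.} We treat the three terms of $\Xi$ separately and estimate $\Pi$ prime by prime. The $p$-part of each of the four factors is at most $1$. Let $p\mid D\bn\bM$.
\begin{itemize}
\item If $p\mid\bM$, the first factor gives $p^{-1}$.
\item If $p\mid\bn$ and $p\mid D$, the fourth factor gives $p^{-1}$.
\item If $p\mid\bn$ and $p\nmid D$, then $p\mid c_0$ and $p\nmid\fd$. The third and fourth factors give $p^{-1/2}$ each.
\item If $p\mid D$ and $p\nmid\bn\bM$, then $p\mid\fd_p\mid b_0$. If $p^2\mid b_0$, the second factor gives $p^{-1}$. If $p\,\|\,b_0$ and $p^2\mid c_0$, the second and third give $p^{-1/2}$ each. Otherwise $p\mid g$, and the second gives $p^{-1/2}$.
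\end{itemize}
Hence $\Pi\ll g^{-1/2}R^{-1}$, where $gR=\rad(D\bn\bM)$. All entries of $\mathbf t$ divide $(gR)^\infty$, and their $g$-parts are determined by $g$. For fixed $R$-parts we have $\sum_g(\lambda(g)/g)^{1/2}\lle1$ by Cauchy--Schwarz. The sum of $1/R$ over all $R$-parts is $\lle1$ by \eqref{rad}. So the total is $\lle K^{r-7/2}H^{-3/2}$. This completes the proof of Proposition \ref{key} and of Theorem \ref{thm1}. \qed

\section{Proofs of the corollaries}

By Stirling's formula, replacing $\Gamma(k-1+z)/\Gamma(k-1)$ by $k^z$ in \eqref{main} changes $\mathcal M_k(0)$ by $O(k^{-1+\varepsilon})$ and turns it into a polynomial in $\log k$. Weyl's character and dimension formulae for ${\rm Sp}(2r)$ give
$$\lim_{\mathbf w\to0}\sum_\epsilon\frac{\exp(x\sum_j\epsilon_jw_j)}{\prod_{i\leq j}(\epsilon_iw_i+\epsilon_jw_j)}=\prod_{1\leq i\leq j\leq r}\frac{2x}{i+j}.$$
The right hand side is $x^6/45$ for $r=3$ and $x^{10}/4725$ for $r=4$. If all $q_j=1$, the leading coefficient is this constant times $(2L(1,\chi_{-4}))^r=(\pi/2)^r$, divided by $L(3,\chi_{-4})=\pi^3/32$ when $r=4$. This proves Corollary \ref{cor1}.

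For Corollary \ref{cor2} we may assume that the $q_j$ are distinct and different from $1$ and $-4$. Then $\mathcal M_k(0)=2^r\mathcal Z(0)$ is a positive constant. If $F$ is the lift of an elliptic form $f$ of weight $2k-2$, then (see \cite[Sections 1 and 2]{Bl})
$$\omega_{F,k}\ll k^{-3+\varepsilon}L(1/2,f\times\chi_{-4}),$$
$$L(s,F\times\chi)=L(s+\tfrac12,\chi)L(s-\tfrac12,\chi)L(s,f\times\chi).$$
We bound the last function at $s=1/2$ by Cauchy's formula on the circle $|s-1/2|=1/\log k$. For $r-1$ of the factors we use the convexity bound $k^{1/2+\varepsilon}$. For the other two we use the standard estimate $\sum_f|L(s,f\times\chi)|^2\ll k^{1+\varepsilon}$, which follows from the large sieve in \cite{La}. So the lifts contribute $O(k^{(r-5)/2+\varepsilon})=o(1)$ to the $r$-th moment.

Theorem \ref{thm1}, with $\Phi\geq0$ and $H=K^{1/3+\varepsilon}$ when $r=4$, now produces a non-lift $F$ with $\omega_{F,k}\prod_jL(1/2,F\times\chi_j)\neq0$. Corollary \ref{cor2} follows from \eqref{boech}.

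\begin{thebibliography}{CFKRS}

\bibitem[An]{An} A. N. Andrianov, \emph{Euler products corresponding to Siegel modular forms of genus 2}, Russian Math. Surveys \textbf{29} (1974), 45--116.

\bibitem[Bl]{Bl} V. Blomer, \emph{Spectral summation formula for ${\rm GSp}(4)$ and moments of spinor $L$-functions}, J. Eur. Math. Soc. \textbf{21} (2019), 1751--1774; arXiv:1602.00780.

\bibitem[BD]{BD} V. Blomer, S. Das, \emph{Moments and joint nonvanishing of symplectic $L$-functions}, arXiv:2604.21195.

\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein, N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005), 33--104.

\bibitem[CIS]{CIS} J. B. Conrey, H. Iwaniec, K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.

\bibitem[Fu]{Fu} M. Furusawa, \emph{On $L$-functions for ${\rm GSp}(4)\times{\rm GL}(2)$ and their special values}, J. Reine Angew. Math. \textbf{438} (1993), 187--218.

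\bibitem[FM]{FM} M. Furusawa, K. Morimoto, \emph{Refined global Gross--Prasad conjecture on special Bessel periods and B\"ocherer's conjecture}, J. Eur. Math. Soc. \textbf{23} (2021), 1295--1331.

\bibitem[GR]{GR} I. S. Gradshteyn, I. M. Ryzhik, \emph{Table of integrals, series, and products}, 7th ed., Academic Press, 2007.

\bibitem[HY]{HY} C. P. Hughes, M. P. Young, \emph{The twisted fourth moment of the Riemann zeta function}, J. Reine Angew. Math. \textbf{641} (2010), 203--236.

\bibitem[Ju]{Ju} M. Jutila, \emph{The fourth moment of central values of Hecke series}, in: Number theory (Turku, 1999), de Gruyter, 2001, 167--177.

\bibitem[Ki]{Ki} Y. Kitaoka, \emph{Fourier coefficients of Siegel cusp forms of degree two}, Nagoya Math. J. \textbf{93} (1984), 149--171.

\bibitem[KST]{KST} E. Kowalski, A. Saha, J. Tsimerman, \emph{Local spectral equidistribution for Siegel modular forms and applications}, Compos. Math. \textbf{148} (2012), 335--384.

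\bibitem[KR]{KR} A. Krieg, M. Raum, \emph{The functional equation for the twisted spinor $L$-series of genus 2}, Abh. Math. Semin. Univ. Hambg. \textbf{83} (2013), 29--52.

\bibitem[La]{La} J. W. C. Lam, \emph{A local large sieve inequality for cusp forms}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014), 757--787.

\bibitem[Mo]{Mo} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. \textbf{227}, Springer, 1971.

\bibitem[Su]{Su} T. Sugano, \emph{On holomorphic cusp forms on quaternion unitary groups of degree 2}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1985), 521--568.

\bibitem[Wa]{Wa} F. Waibel, \emph{Moments of spinor $L$-functions and symplectic Kloosterman sums}, arXiv:1805.11502.

\bibitem[Yo]{Yo} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, arXiv:2208.03358.

\bibitem[Zh]{Zh} S. Zhao, \emph{Weighted low-lying zeros of $L$-functions attached to Siegel modular forms}, arXiv:2403.19687.

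\end{thebibliography}

\end{document}
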